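\documentclass[12pt]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{definition}[thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\MV}{MV}
\DeclareMathOperator{\Hom}{Hom}

\title[Families with given mixed degree]{Families of lattice polytopes having given mixed degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The mixed degree of a family of lattice polytopes records how many of them can be added before an interior lattice point appears. Consider at most $n$ lattice polytopes of dimension $n$ with mixed degree $d\geq 1$. We show that one lattice projection maps all but $O(d)$ of them onto the same unimodular simplex of dimension $n-O(d)$. The remaining polytopes can be controlled in dimension $n-O(d^2)$. These orders are optimal. This extends the Cayley decomposition theorem of Haase, Nill and Payne to families. As an application we obtain a bound on mixed volumes that does not depend on $n$.
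\end{abstract}

\maketitle

\section{Introduction and main results}

Let $M\cong\Z^n$ be a lattice. A lattice polytope in $M_\R=M\otimes_\Z\R$ is \emph{hollow} if it has no interior lattice point. We write $\Delta_m=\conv(0,e_1,\ldots,e_m)\subseteq\R^m$. A \emph{lattice projection} is a surjective homomorphism of lattices, extended to the real vector spaces. Volumes and mixed volumes are normalized by $\Vol(\Delta_n)=\MV(\Delta_n,\ldots,\Delta_n)=1$.

An $n$-dimensional lattice polytope $P$ has degree at most $d<n$ if and only if $(n-d)P$ is hollow. Answering a question of Batyrev and Nill \cite{BN07} and a conjecture of Batyrev, the paper \cite{HNP09} describes the polytopes whose degree is small compared to their dimension:

\begin{thm}[Haase, Nill, Payne]\label{hnp}
Let $P$ be an $n$-dimensional lattice polytope of degree $d\geq1$.
\begin{enumerate}
\item Some lattice projection maps $P$ onto a translate of $\Delta_m$, where $m\geq n-(d^2+19d-4)/2$.
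\item $\Vol(P)$ is bounded in terms of $d$ and the number of interior lattice points of $(n-d+1)P$.
\end{enumerate}
\end{thm}

Replacing multiples of one polytope by Minkowski sums of different polytopes leads to the mixed degree \cite{Nil20}. We need it only for full-dimensional polytopes.

\begin{definition}
A family $P_1,\ldots,P_k\subseteq M_\R$ of $n$-dimensional lattice polytopes has \emph{mixed degree at most $d$} if $k\geq n-d$ and any $n-d$ of its members have a hollow Minkowski sum. For $d\geq n$ the condition is void.
\end{definition}

In \cite{Nil20} Nill proposed to carry the structure theory of \cite{BN07,Nil08,HNP09} over to the mixed degree. The case of $n$ polytopes and $d=1$ had been posed earlier as a problem by Soprunov \cite{BNR08}. For $d=0$ all members are translates of one unimodular simplex \cite[Prop.~2.7]{CCD13}. For $d=1$ the following was shown in \cite{BB20}, where the case $n=3$ is also classified:

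\begin{thm}[Balletti, Borger]
Fix $n\geq4$. Up to equivalence and finitely many exceptions, every family of $n$ lattice polytopes of dimension $n$ with mixed degree one has a lattice projection that maps all members onto translates of $\Delta_{n-1}$.
\end{thm}

We know of no earlier structure result for $d\geq2$. Our main theorem treats all $d$, uniformly in the dimension. Throughout, $C$ is a sufficiently large absolute constant.

\begin{thm}\label{main}
Let $d\geq1$ and $k\leq n$. Let $P_1,\ldots,P_k\subseteq M_\R$ be $n$-dimensional lattice polytopes with mixed degree at most $d$. Then there is a lattice projection $\pi\colon M\to\Z^m$ with
\[m\geq n-Cd\]
such that $\pi(P_i)$ is a translate of $\Delta_m$ for all but at most $Cd$ indices $i$.
\end{thm}

For $k=n-d$ the only hypothesis is that $P_1+\cdots+P_k$ is hollow. If all $P_i$ coincide, we recover Theorem \ref{hnp}(1) with a bound linear in $d$.

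\begin{example}
Both bounds have the right order. For $n\geq 2d$, the family of $d$ copies of $2\Delta_n$ and $n-d$ copies of $\Delta_n$ has mixed degree at most $d$, and $2\Delta_n$ does not project onto any $\Delta_m$ with $m\geq1$. The $(n-d)$-fold lattice pyramid over $(d+1)\Delta_d$ has degree $d$, and it projects onto $\Delta_m$ only if $m\leq n-d$.
\end{example}

So exceptional members cannot be avoided. They can be controlled in a smaller quotient:

\begin{thm}\label{all}
In the situation of Theorem \ref{main} there are a lattice projection $\pi\colon M\to\Z^m$ and positive integers $a_1,\ldots,a_k$ such that $\pi(P_i)$ lies in a lattice translate of $a_i\Delta_m$ for every $i$, and
\[m\geq n-Cd^2,\qquad \sum_{i=1}^k(a_i-1)\leq Cd.\]
\end{thm}

Conversely, $n$ polytopes admitting such $\pi$ and $a_i$ have mixed degree at most $n-m+\sum_i(a_i-1)$, because $m\Delta_m$ is hollow. Hence Theorem \ref{all} characterizes the families of bounded mixed degree. In contrast to the case of a single polytope, the quadratic term is necessary:

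\begin{prop}\label{sharp}
Let $h\geq2$ and $n\geq h^2+2h$. There are $n$ lattice polytopes of dimension $n$ with mixed degree at most $2h-1$ such that
\[n-m+\sum_i(a_i-1)\geq h^2/2\]
whenever a lattice projection to $\Z^m$ maps each $P_i$ into a translate of $a_i\Delta_m$, with positive integers $a_i$.
\end{prop}

Theorem \ref{all} yields the mixed version of Theorem \ref{hnp}(2):

\begin{cor}\label{volume}
Let $P_1,\ldots,P_k$ be $n$-dimensional lattice polytopes whose sum has exactly $g\geq1$ interior lattice points, and let $d=n-k\geq0$. Then all mixed volumes
\[\MV(P_1,\ldots,P_k,P_{i_1},\ldots,P_{i_d}),\qquad 1\leq i_1,\ldots,i_d\leq k,\]
are bounded by a function of $d$ and $g$ alone.
\end{cor}

These mixed volumes are the degrees of the generic $d$-dimensional complete intersection with Newton polytopes $P_1,\ldots,P_k$. The Calabi--Yau complete intersections that come from reflexive sums of full-dimensional polytopes belong to the case $g=1$. We have not optimized any constants, and our results say nothing about families of lower-dimensional polytopes.

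\medskip

The starting point of the proof is the idea of \cite{Nil08}. A bound on the heights of the lattice points in the fundamental parallelepiped of a simplex confines all these points to few coordinates, and further vertices can then be absorbed one at a time. In \cite{HNP09} this idea led to Theorem \ref{hnp}. For a family there is no simplex to start with, and each polytope may be used only once. We produce the simplex by a computation in a modular group algebra, in the manner of Olson \cite{Ols69}.

Section 2 treats families whose members almost contain a common simplex. Section 3 reduces every family with hollow sum to this case. Section 4 contains the proofs of Theorems \ref{main} and \ref{all} and of Proposition \ref{sharp}, and Section 5 that of Corollary \ref{volume}. Constants implied by $O(\cdot)$ are absolute, and $\{x\}$ is the fractional part of $x\in\R$.

\section{Families close to a common simplex}

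The aim of this section is the following special case of Theorem \ref{main}.

\begin{prop}\label{close}
Let $\delta,\rho\geq1$ and $k=n-\delta$. Let $P_1,\ldots,P_k$ be $n$-dimensional lattice polytopes with hollow sum. Assume that there is an $n$-dimensional lattice simplex $Q$ such that
\begin{enumerate}
\item[(a)] each $P_i$ contains all but at most $\rho$ vertices of $Q$,
\item[(b)] each vertex of $Q$ lies in more than $2\rho+4\delta+1$ of the $P_i$.
\end{enumerate}
Then a lattice projection $M\to\Z^m$ with $m\geq n-8\delta$ maps all but at most $4\delta$ of the $P_i$ onto translates of $\Delta_m$.
\end{prop}

We place the polytopes at height one in $M\oplus\Z$ and use the vertices $e_0,\ldots,e_n$ of $Q$ as a basis. Then $M\oplus\Z$ becomes a lattice $\Gamma$ with $\Z^{n+1}\subseteq\Gamma\subseteq\R^{n+1}$, and the height is the sum of the coordinates. The next lemma replaces the height bound used in \cite{Nil08}.

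\begin{lemma}\label{height}
Let $0\leq t\leq4\delta+1$. For $\alpha=1,\ldots,t$ let $w_\alpha\in P_{i_\alpha}$ and $\tau_\alpha\in[0,1]$, where the indices $i_\alpha$ are distinct. Put $x=\sum_\alpha\tau_\alpha w_\alpha$. Then every $g\in\Gamma$ satisfies
\[\sum_{j=0}^n\{g_j+x_j\}-\sum_{\alpha=1}^t\tau_\alpha\leq\delta.\]
\end{lemma}

\begin{proof}
Suppose not, and put $\lambda_j=1-\{g_j+x_j\}$. Then $x+\lambda\in\Gamma$, and its height is a positive integer less than $n+1-\delta=k+1$. After adding $1$ to some of the $\lambda_j$, the height is $k$ and $0<\lambda_j\leq2$ for all $j$.

Let $\omega_{i_\alpha}=1-\tau_\alpha$, and $\omega_i=1$ for all other $i$. Let $J_i=\{j:e_j\in P_i\}$ and $Q_i=\conv(e_j:j\in J_i)$. By the supply--demand theorem, $\sum_i\omega_iQ_i$ consists of the points $\mu$ of height $\sum_i\omega_i$ with
\[\sum_{j\in X}\mu_j\leq\sum_{i\,:\,J_i\cap X\neq\emptyset}\omega_i\qquad\text{for all }X\subseteq\{0,\ldots,n\}.\]
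The point $\lambda$ has this height, and it satisfies the inequality strictly for every non-empty proper subset $X$. Indeed, if $|X|>\rho$, then by (a) the right side is $\sum_i\omega_i$, and all $\lambda_j$ are positive. If $|X|\leq\rho$, then the left side is at most $2\rho$, while by (b) the right side exceeds $2\rho$.

So $\lambda$ is an interior point of $\sum_i\omega_iP_i$. Therefore $x+\lambda$ is an interior lattice point of $\sum_iP_i$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{close}]
Call $j$ \emph{fractional} if $g_j\notin\Z$ for some $g\in\Gamma$. For such $j$ the mean of $\{g_j\}$ over the finite group $\Gamma/\Z^{n+1}$ is at least $1/4$. By Lemma \ref{height} with $t=0$, there are at most $4\delta$ fractional coordinates. (This is the support bound of \cite{Nil08}, in a slightly weaker form.) Let $T$ consist of $0$ and the fractional coordinates.

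We enlarge $T$ greedily. Suppose that a polytope not used so far contains a lattice point $w$ whose restriction to the complement of $T$ is neither zero nor a standard basis vector. Then we mark this polytope as used and add $\supp(w)$ to $T$. Let $w_\alpha$ be the point chosen in step $\alpha$, and let $N_\alpha\neq\emptyset$ be the set of coordinates that enter $T$ in this step.

\medskip
\textbf{Claim:} After $t\leq4\delta+1$ steps we have $\sum_{\alpha=1}^t|N_\alpha|\leq4\delta$.
\medskip

Granting the claim, the process stops after at most $4\delta$ steps, with $|T|\leq8\delta+1$. Put $m=n+1-|T|$. The coordinates outside $T$ define a homomorphism $M\to\Z^m$, which is surjective because $0\in T$. It maps every unused polytope into $\Delta_m$, hence onto $\Delta_m$, since the image is an $m$-dimensional lattice polytope.

To prove the claim, we choose $\tau_t,\tau_{t-1},\ldots,\tau_1\in[0,1]$, in this order, so that $x=\sum_\alpha\tau_\alpha w_\alpha$ satisfies
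\begin{equation}\label{gain}
\sum_{j\in N_\alpha}\{x_j\}-\tau_\alpha\geq|N_\alpha|/4\qquad\text{for all }\alpha.
\end{equation}
The points $w_\beta$ with $\beta<\alpha$ vanish on $N_\alpha$. So for $j\in N_\alpha$ we have $x_j=y_j+\tau_\alpha w_{\alpha,j}$, where $y_j$ is already fixed and $w_{\alpha,j}$ is a non-zero integer.

If $|N_\alpha|\geq2$, the mean of the left side of \eqref{gain} over $\tau_\alpha\in[0,1]$ is $(|N_\alpha|-1)/2\geq|N_\alpha|/4$. Now let $N_\alpha=\{j\}$, so that $b=w_{\alpha,j}\notin\{0,1\}$. If $|b|\geq2$, the mean over $\tau_\alpha\in[0,1/|b|]$ is $\frac12-\frac1{2|b|}\geq\frac14$. If $b=-1$, take $\tau_\alpha=0$ when $\{y_j\}\geq\frac14$, and $\tau_\alpha=\{y_j\}+\frac14$ otherwise. Thus \eqref{gain} can always be achieved. Summing it over $\alpha$ and applying Lemma \ref{height} with $g=0$ proves the claim.
\end{proof}

\section{Finding a common simplex}

In this section $P_1,\ldots,P_k$ are $n$-dimensional lattice polytopes with hollow sum, and $k=n-d$ with $d\geq1$. We assume $n\geq C_0d$ for a sufficiently large absolute constant $C_0$.

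\begin{prop}\label{reduce}
There are a lattice projection onto a lattice of rank $n-O(d)$ and $n-O(d)$ of the polytopes whose images, suitably translated, satisfy the hypotheses of Proposition \ref{close} with $\delta=O(d)$.
\end{prop}

Subfamilies of our family have hollow sums. The following operation also preserves hollowness.

\begin{lemma}\label{contract}
Let $a\neq b$ be lattice points of $P_k$, and let $\pi$ be the lattice projection along $\R(a-b)$. Then $\pi(P_1)+\cdots+\pi(P_{k-1})$ is hollow.
\end{lemma}

\begin{proof}
Let $y$ be an interior lattice point of this sum. The line $\pi^{-1}(y)$ meets the interior of $P_1+\cdots+P_{k-1}$ in an open interval. Adding the segment $[b,a]$ gives an open interval of lattice length more than one, on a lattice line, in the interior of $P_1+\cdots+P_k$. It contains a lattice point, a contradiction.
\end{proof}

We call this \emph{contracting} $a-b$. It uses up the polytope $P_k$.

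Let $U=\Hom(M,\C)$. In each $P_i$ choose an $n$-dimensional lattice simplex, with vertex set $A_i$. For $u\in U$ let $s_i(u)\in U$ be the linear part of the affine function that agrees with $a\mapsto u(a)^2$ on $A_i$. For two indices $i,j$ let $\mathcal C_{ij}$ be the $\Q$-span of the cubic forms
\begin{equation}\label{cubic}
u\mapsto u(w)\,(s_i(u)-s_j(u))(v)-u(v)\,(s_i(u)-s_j(u))(w),\qquad v,w\in M.
\end{equation}
Their common zero set is
\[Z_{ij}=\{u\in U: s_i(u)-s_j(u)\in\C u\}.\]

The \emph{leading form} of a Laurent polynomial $\sum_ac_aX^a$ is the lowest non-zero homogeneous part of the power series $u\mapsto\sum_ac_ae^{u(a)}$. For $v\in M$ write $v=\sum_{a\in A_i}c_aa$ with $c_a\in\Q$ and $\sum_a c_a=0$. Then $f_{i,v}=\sum_a c_aX^a$ has the expansion $u(v)+\frac12s_i(u)(v)+\cdots$. Hence the expansion of $2(f_{i,v}f_{j,w}-f_{i,w}f_{j,v})$ is \eqref{cubic} plus terms of higher order. So every non-zero element of $\mathcal C_{ij}$ is the leading form of a rational Laurent polynomial supported in $A_i+A_j$.

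\begin{lemma}\label{codim}
Consider a graph on $\{1,\ldots,k\}$ with all degrees at most $D\geq 1$, and choose $c_\varepsilon\in\mathcal C_{ij}$ for each edge $\varepsilon=\{i,j\}$. Then the common zero set of the $c_\varepsilon$ has codimension $r\leq3Dd$ in $U$.
\end{lemma}

\begin{proof}
Assume $r>3Dd$. A basis $v_1,\ldots,v_n$ of $M$ gives coordinates $y_j=u(v_j)$ on $U$. Choose rational linear forms $\ell_1,\ldots,\ell_{n-r}$ that together with the $c_\varepsilon$ have only the trivial zero. The ideal generated by all these forms contains all monomials of some degree $e$. This remains true modulo every large prime $p$.

Therefore $(y_1\cdots y_n)^{p-1}\in\F_p[y]$ is a linear combination of products
\[\mu\prod_\varepsilon c_\varepsilon^{\alpha_\varepsilon}\prod_j\ell_j^{\beta_j}\]
of degree $n(p-1)$, where $\mu$ is a monomial of degree less than $e$. One of these products is non-zero in $S=\F_p[y]/(y_1^p,\ldots,y_n^p)$. The $p$-th power of a form of positive degree vanishes in $S$. So all exponents $\alpha_\varepsilon,\beta_j$ of this product are at most $p-1$, and $3\sum_\varepsilon\alpha_\varepsilon\geq r(p-1)-e$.

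Keep $\lfloor\alpha_\varepsilon/D\rfloor$ of the factors $c_\varepsilon$ and expand everything else into monomials. We obtain a product of $q=\sum_\varepsilon\lfloor\alpha_\varepsilon/D\rfloor$ cubics and $n(p-1)-3q$ variables that is non-zero in $S$. Since $r>3Dd$, we have $q-dp\to\infty$ as $p\to\infty$.

Replace each cubic factor $c_\varepsilon$, $\varepsilon=\{i,j\}$, by a Laurent polynomial supported in $A_i+A_j$ with this leading form. Replace each factor $y_j$ by some $f_{i,v_j}$, where $i$ is at our disposal. For large $p$ all these Laurent polynomials have $p$-integral coefficients. Let $F$ be their product and $t_i$ the number of times that $A_i$ is used. The cubic factors use each $A_i$ fewer than $p$ times, and
\[kp-\sum_it_i=kp-n(p-1)+q\geq q-dp.\]
So for large $p$ we can arrange $t_i\leq p$ for all $i$, and then $t_i\leq p-n-1$ for some $i$.

Identify $S$ with the group algebra $\F_p[M/pM]$ via $y_j=X^{v_j}-1$. The leading form of a Laurent polynomial is also the lowest part of its Taylor expansion in these variables, and $S$ vanishes in degrees above $n(p-1)$. Hence the image of $F$ in $S$ is a non-zero multiple of $\prod_j(X^{v_j}-1)^{p-1}$, which is the sum of all group elements. Thus the lattice points of $\sum_it_iP_i$ meet every class of $M/pM$.

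The polytope $\sum_i(p-t_i)P_i$ has an interior lattice point $z$, because each $(n+1)P_i$ has one. Choose a lattice point $x\in\sum_it_iP_i$ with $x+z\in pM$. Then $(x+z)/p$ is an interior lattice point of $\sum_iP_i$, a contradiction.
\end{proof}

We use the existence of expanders \cite{Bol88}: there is an absolute constant $D$ such that for every $k$ some graph on $k$ vertices has all degrees at most $D$, and joins every set $X$ of at most $k/2$ vertices to its complement by at least $|X|$ edges.

\begin{lemma}\label{variety}
There are an irreducible subvariety $Z\subseteq U$ of codimension $r=O(d)$ and a set $I$ of at least $k-2r$ indices such that $Z\subseteq Z_{ij}$ for all $i,j\in I$.
\end{lemma}

\begin{proof}
Go through the edges $\varepsilon=\{i,j\}$ of such a graph in some order. Choose $c_\varepsilon\in\mathcal C_{ij}$ so that it does not vanish identically on any irreducible component of the zero set of the previous cubics, unless this component lies in $Z_{ij}$. This only requires avoiding finitely many proper subspaces of $\mathcal C_{ij}$. By Lemma \ref{codim}, the final zero set has a component $Z$ of codimension $r\leq3Dd$.

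At each edge with $Z\not\subseteq Z_{ij}$, the maximal dimension of a component containing $Z$ drops. So there are at most $r$ such edges, and we delete them. The connected components with at most $k/2$ vertices then contain at most $2r$ vertices in total. As $k>2r$, there is a connected component $I$ with at least $k-2r$ vertices. Finally, the condition $Z\subseteq Z_{ij}$ is an equivalence relation on the indices.
\end{proof}

The next two lemmas turn $Z$ into coincidences of vertices. The first is close to Kneser's theorem for products of linear codes \cite{MZ15}. The passage to a tangent space in the second resembles the proof in \cite{CM22} that geometric rank bounds slice rank. For a space $H$ of functions, $H^2$ denotes the span of all products of two elements of $H$.

\begin{lemma}\label{kneser}
Let $H$ be a space of complex functions on a finite set $\Omega$. Assume that $H$ contains the constants and $\dim H^2\leq\dim H+\kappa$. Let $B,B'\subseteq\Omega$ be such that restriction gives isomorphisms $H\cong\C^B$ and $H\cong\C^{B'}$. Then for all but at most $4\kappa$ points $b\in B$ there is $b'\in B'$ with $h(b)=h(b')$ for all $h\in H$.
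\end{lemma}

\begin{proof}
Let $(h_b)_{b\in B}$ be the basis of $H$ dual to $B$. The space $K$ of functions in $H^2$ that vanish on $B$ has dimension at most $\kappa$, and it contains $h_bh_c$ for $b\neq c$. The matrix $(h_b(b'))$, with rows indexed by $B'$, is invertible and has row sums one. So it suffices to show that the set $R$ of rows with at least two non-zero entries has size $t\leq4\kappa$.

Choose a set $X$ of $t$ columns on which the rows in $R$ are linearly independent. For $Y\subseteq B$ let $R_Y$ be the set of rows in $R$ that vanish on $Y$. If $Y$ is uniformly random, the expectation of $|X\setminus Y|-|R_Y|$ is at least $t/2-t/4$. Fix $Y$ for which this difference is at least $t/4$. A generic combination $h$ of the $h_b$ with $b\in Y$ is non-zero at all points of $R\setminus R_Y$. The functions $hh_c$ with $c\in X\setminus Y$ lie in $K$, and their restrictions to $R$ span a space of dimension at least $|X\setminus Y|-|R_Y|$. Hence $t/4\leq\kappa$.
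\end{proof}

We may assume $1\in I$. Put $\rho=8r+8$.

\begin{lemma}\label{match}
There are a subspace $L\subseteq M\otimes\C$ of dimension $r$ and a set $B\subseteq A_1$ of $n-r+1$ points with the following property. For each $i\in I$ there are $B_i\subseteq B$ with $|B\setminus B_i|\leq\rho$ and an injection $a_i\colon B_i\to A_i$ such that the class of $a_i(b)-b$ modulo $L$ does not depend on $b$.
\end{lemma}

\begin{proof}
Let $z\neq0$ be a smooth point of $Z$, let $W\subseteq U$ be the tangent space at $z$, and put $L=W^\perp$. Choose $B\subseteq A_1$ so that the affine functions with linear part in $W$ restrict isomorphically onto $\C^B$. For $i=1$ there is nothing to prove, so let $i\neq1$.

For $u\in Z$ near $z$ we have $s_1(u)-s_i(u)=2\lambda(u)u$ with a holomorphic function $\lambda$. Let $\Omega=A_1\sqcup A_i$. Let $E$ be the space of functions on $\Omega$ that are given on $A_1$ and on $A_i$ by affine functions with the same linear part. Then $\dim E=n+2$. Define $\phi(u)\in E$ as $u$ on $A_1$ and as $u+\lambda(u)$ on $A_i$. Since $s_i(u)+2\lambda(u)u=s_1(u)$, we have $\phi(u)^2\in E$.

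Along a holomorphic curve in $Z$ through $z$ with tangent vector $w\in W$, expand $\phi=\phi_0+\tau\phi_w+\tau^2\psi+\cdots$. The coefficients lie in $E$, and $\phi_w$ equals $w$ on $A_1$ and $w+d\lambda_z(w)$ on $A_i$. Comparing coefficients in $\phi^2$ gives
\[\phi_0\phi_w\in E,\qquad \phi_w^2+2\phi_0\psi\in E.\]
Let $H\subseteq E$ be spanned by the constants and all $\phi_w$. It has dimension $n-r+1$. The first relation shows $\phi_0H\subseteq E$, and by polarization the second shows $H^2\subseteq E+\phi_0E$. Therefore
\[\dim H^2\leq2\dim E-\dim H=\dim H+2r+2.\]

Restriction to $A_i$ is injective on $H$. So Lemma \ref{kneser} applies to $B$ and a suitable $B'\subseteq A_i$. For all but at most $\rho$ points $b\in B$ we obtain $a_i(b)\in A_i$ with $w(b)=w(a_i(b))+d\lambda_z(w)$ for all $w\in W$. The map $a_i$ is injective because $H$ separates the points of $B$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{reduce}]
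We start from the family $(P_i)_{i\in I}$ and apply Lemma \ref{contract} repeatedly. Let $\Lambda\subseteq M_\R$ be the span of the vectors contracted so far. Contracting a vector that already lies in $\Lambda$ will just mean discarding its polytope. The rank of the quotient lattice minus the number of remaining polytopes is then always at least $d$.

For remaining indices $i\neq j$ and $b,b'\in B_i\cap B_j$, the lattice vector
\[(a_i(b)-a_i(b'))-(a_j(b)-a_j(b'))\]
lies in $L$. If it does not lie in $\Lambda$, we contract both differences, using up $P_i$ and $P_j$. This increases $\dim_\R(\Lambda\cap L)$, so it happens at most $r$ times. Afterwards all these vectors lie in $\Lambda$, and $\dim\Lambda\leq2r$.

Fix a remaining index $j$. Translate each remaining $P_i$ so that $a_i(b)\equiv a_j(b)$ modulo $\Lambda$ for all $b\in B_i\cap B_j$. The points $a_j(b)$, $b\in B_j$, are affinely independent. So we can select $n-O(d)$ of them whose images modulo $\Lambda$ are still affinely independent. The image of each remaining polytope misses at most $\rho$ of the selected points. Hence at most $2\rho$ of these points are missed by more than half of the polytopes. We drop them, and let $Q$ be the convex hull of the others.

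The simplex $Q$ has codimension $O(d)$ in $M_\R/\Lambda$. As long as this codimension is positive, we contract an edge of a remaining polytope that is not parallel to the affine hull of $Q$. The vertices of $Q$ stay affinely independent, and after $O(d)$ steps $Q$ is full-dimensional.

Altogether we have lost $O(d)$ dimensions and $O(d)$ polytopes, so $1\leq\delta=O(d)$. Condition (a) of Proposition \ref{close} holds. Each vertex of $Q$ lies in at least $n/2-O(d)$ of the polytopes, which gives (b) if $C_0$ is large enough.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{all} and of Proposition \ref{sharp}}

\begin{proof}[Proof of Theorem \ref{main}]
If $n<C_0d$, take $m=0$. Otherwise apply Proposition \ref{reduce} to $n-d$ of the polytopes, then apply Proposition \ref{close}, and compose the two projections. The at most $d$ polytopes that were left out count as exceptions.
\end{proof}

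For a polytope $K\subseteq\R^m$, the least $a$ such that $K$ lies in a translate of $a\Delta_m$ is
\[a(K)=\max_{z\in K}\sum_{j=1}^mz_j-\sum_{j=1}^m\min_{z\in K}z_j.\]
This quantity is additive under Minkowski sums. If $K$ is an $m$-dimensional lattice polytope and $m\geq1$, then $a(K)$ is a positive integer and the translation is by a lattice vector.

\begin{proof}[Proof of Theorem \ref{all}]
We may assume that $n/d^2$ exceeds a large absolute constant, since otherwise $m=0$ and $a_i=1$ will do. Take $\pi\colon M\to\Z^m$ from Theorem \ref{main}. Let $G$ be the set of those $i$ for which $\pi(P_i)$ is a translate of $\Delta_m$. Put
\[R=\sum_{i\notin G}\pi(P_i),\qquad\delta=d+k-|G|=O(d).\]

The polytopes with $i\notin G$, together with $n-\delta$ of those with $i\in G$, form a family of size $n-d$, so their sum is hollow. For $i\in G$, the differences of vertices of $P_i$ with the same image span the kernel of $\pi$, because $\dim P_i=n$. So we can contract a basis of the kernel by using up $n-m$ polytopes from $G$. It follows that $R+(m-\delta)\Delta_m$ is hollow.

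Identify $\Z^m$ with the vectors in $\Z^{m+1}$ of coordinate sum zero, and $\Delta_m$ with a translate of $\conv(e_0,\ldots,e_m)$. Translate $R$ so that $0$ is a vertex. Then
\begin{equation}\label{frac}
\sum_{j=0}^m\{z_j\}\leq\delta\qquad\text{for all }z\in R.
\end{equation}
Indeed, otherwise the positive numbers $\lambda_j=1-\{z_j\}$ have an integral sum of at most $m-\delta$. After adding an integer to $\lambda_0$, the point $z+\lambda$ is an interior lattice point of $R+(m-\delta)\Delta_m$.

By \eqref{frac}, a point of $R$ near $0$ has at most $\delta$ negative coordinates. Let $z$ be a vertex of $R$. Applying \eqref{frac} to $\eta z$ and $(1-\eta)z$ for small $\eta>0$ shows $|\supp(z)|\leq2\delta$.

Start with $T=\{0\}$. As long as some vertex of $R$ has a negative coordinate outside $T$, add its support to $T$. If $z^{(1)},\ldots,z^{(t)}$ are the chosen vertices, then $\sum_\alpha\eta^\alpha z^{(\alpha)}\in R$ has at least $t$ negative coordinates for small $\eta>0$. So $t\leq\delta$. In the end $|T|\leq2\delta^2+1$, and all coordinates outside $T$ are non-negative on $R$.

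Put $f(z)=\sum_{j\notin T}\min(z_j,1)$. For $y\geq0$ we have $\int_0^1\{\tau y\}\,d\tau\geq\min(y,1)/4$. Integrating \eqref{frac} along the segment $[0,z]$ therefore gives $f\leq4\delta$ on $R$. Let $z^*$ maximize $f$ on $R$, and put $T'=\{j\notin T:z_j^*\geq1\}$. Then $|T'|\leq4\delta$. For $z\in R$ the one-sided derivative of $f$ at $z^*$ in direction $z-z^*$ is non-positive, and each $j\in T'$ contributes at least $-1$ to it. Hence
\[\sum_{j\notin T\cup T'}z_j\leq\sum_{j\notin T\cup T'}z_j^*+|T'|=f(z^*)\leq4\delta.\]

Compose $\pi$ with the projection to the $m'\geq m-2\delta^2-4\delta$ coordinates outside $T\cup T'$, and call the result $\pi'$. For $i\in G$ the polytope $\pi'(P_i)$ is a translate of $\Delta_{m'}$. The image of $R$ lies in $4\delta\Delta_{m'}$, so $\sum_{i\notin G}a(\pi'(P_i))\leq4\delta$. Thus $\pi'$ and $a_i=a(\pi'(P_i))$ are as required.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sharp}]
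Label $h^2$ of the coordinates of $\R^n$ by pairs $(c,j)$ with $1\leq c,j\leq h$, and put $v_{c,j}=-e_{c,j}+\sum_{l\neq j}e_{c,l}$. Let $P_1=\cdots=P_{n-1}=\Delta_n$, and let $P_n$ be the convex hull of $\Delta_n$ and all $v_{c,j}$.

A point $z\in P_n$ has coordinate sum at most $h$, and all its coordinates are at least $-1$. If $t_{c,j}$ is the weight of $v_{c,j}$ in a convex combination giving $z$, then $z_{c,j}\geq\sum_lt_{c,l}-2t_{c,j}$. For each $c$ this is negative for at most one $j$. So $z$ has at most $h$ negative coordinates.

An interior lattice point of $P_n+b\Delta_n$ exceeds some $z\in P_n$ in every coordinate. Its coordinate sum is therefore at least $n-h$, and it is less than $h+b$. Hence $P_n+(n-2h)\Delta_n$ is hollow. So is $(n-2h+1)\Delta_n$, and the mixed degree is at most $2h-1$.

Now let $\pi$ and the $a_i$ be given. The claimed inequality is clear if $m=0$, or if $a_i\geq2$ for all $i<n$. Otherwise $\pi$ maps $\Delta_n$ onto a translate of $\Delta_m$, which partitions the vertices of $\Delta_n$ into $m+1\geq 2$ blocks. The barycentric coordinates of $\Delta_m$ pull back to the block sums of those of $\Delta_n$. Each block sum has minimum at most $0$ on $P_n$, and the minimum is $-1$ for a block $\{e_{c,j}\}$. At most $2(n-m)$ vertices lie in blocks of size greater than one. Therefore $a_n-1\geq\max(0,h^2-2(n-m))$, which implies $n-m+a_n-1\geq h^2/2$.
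\end{proof}

\section{Proof of Corollary \ref{volume}}

We follow the plan of \cite[Section 4]{HNP09}: bound one fiber of the projection, and then integrate. Here the fiber need not be a lattice polytope, so we also have to bound its denominators. In this section \emph{bounded} means bounded in terms of $d$ and $g$.

We use the following result of Lagarias and Ziegler \cite{LZ91}. For fixed $\ell$, $q$ and $g$, consider the $\ell$-dimensional polytopes with vertices in $\frac1q\Z^\ell$ and with at least one and at most $g$ interior points in $\Z^\ell$. Up to affine automorphisms of $\Z^\ell$, there are only finitely many of them.

Put $K=P_1+\cdots+P_k$. If $n$ is bounded, then so is $\Vol(K)$, and the corollary follows from the monotonicity of mixed volumes. So let $n$ be large, in particular $n>g$. If $k-1$ of the polytopes had a non-hollow sum, then adding the vertices of the last one would give more than $n$ interior lattice points of $K$. Hence the mixed degree is at most $d+1$. Take $\pi\colon M\to\Z^m$ and the $a_i$ from Theorem \ref{all}. Then $\ell=n-m$ is bounded.

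Translate the polytopes so that $\pi(P_i)\subseteq a_i\Delta_m$. On any multiple $a\Delta_m$ we use the homogeneous coordinates $z_0,\ldots,z_m\geq0$ with sum $a$. Put $G=\{i:a_i=1\}$ and $R=\sum_{i\notin G}P_i$. Let $A\geq1$ be a bounded integer with $\sum_{i\notin G}a_i\leq A$. Fix an interior lattice point $x$ of $K$, and put $y=\pi(x)$ and $F=K\cap\pi^{-1}(y)$. Note that $y_j\geq1$ for all $j$.

\begin{lemma}\label{denom}
The vertices of $F$ have bounded denominators.
\end{lemma}

\begin{proof}
Take variables $\theta_v\geq0$ for the vertices $v$ of $R$, and $\xi_{i,w}\geq0$ for the vertices $w$ of $P_i$, $i\in G$. Then $F$ is the image of the polytope defined by
\[\sum_v\theta_v=1,\qquad\sum_w\xi_{i,w}=1\ \ (i\in G),\qquad\sum_v\theta_v\pi(v)+\sum_{i,w}\xi_{i,w}\pi(w)=y.\]
Consider a vertex of this polytope, and delete the variables that vanish there. The remaining system has a unique solution. Regard $\xi_{i,w}$ as an edge between $i$ and the index $j$ with $\pi(w)=e_j$. By uniqueness, these edges form a forest on $G\sqcup\{0,\ldots,m\}$. Each connected component $G'\sqcup J$ yields the equation
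\[\sum_v\theta_v\sum_{j\in J}\pi(v)_j=\sum_{j\in J}y_j-|G'|.\]

Conversely, every solution $\theta$ of these equations extends to the $\xi_{i,w}$ by successively removing leaves, and the $\xi_{i,w}$ are integral combinations of $1$ and the $\theta_v$. So these equations and $\sum_v\theta_v=1$ determine $\theta$.

Their right sides are non-negative integers with sum at most $A$. If a right side is zero, then so are all coefficients on the left. Hence $\theta$ is the unique solution of at most $A+1$ equations with coefficients in $\{0,\ldots,A\}$, and Cramer's rule gives the claim.
\end{proof}

\begin{lemma}\label{margin}
There are $\eta>0$, depending only on $A$, and $\bar z\in\pi(R)$ with $y_j-\bar z_j\geq\eta$ for all $j$.
\end{lemma}

\begin{proof}
Since $y$ is an interior point of $\pi(R)+|G|\Delta_m$, some $z\in\pi(R)$ satisfies $z_j<y_j$ for all $j$. The set $T=\{j:z_j\geq1/2\}$ has at most $2A$ elements. So there are only finitely many possibilities, in terms of $A$, for the image of $\pi(R)$ in $\R^T$ and the numbers $\min(y_j,A+1)$, $j\in T$. Hence some $z'\in\pi(R)$ satisfies $y_j-z'_j\geq\eta_0$ for all $j\in T$, where $\eta_0>0$ depends only on $A$.

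Put $\bar z=z+(z'-z)/(4A)$. Then $y_j-\bar z_j\geq\eta_0/(4A)$ for $j\in T$, and $\bar z_j\leq3/4$ for $j\notin T$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{volume}]
The fiber $F$ has dimension $\ell$, and its relative interior contains at least one and at most $g$ lattice points. By Lemma \ref{denom} and \cite{LZ91}, there are lattice coordinates $t_1,\ldots,t_\ell$ on $\ker\pi$ in each of which $F$ has width at most a bounded number $w$.

Fix $l\in\{1,\ldots,\ell\}$. By the Hahn--Banach theorem, $t_l$ and $-t_l$ extend to real linear forms $u_l^+$ and $u_l^-$ on $M_\R$ whose maxima on $K$ are attained on $F$. The form $u_l^++u_l^-$ factors through $\pi$. So there are $c_l\in\R_{\geq0}^{m+1}$, with at least one entry zero, and numbers $b_{il}$ such that
\begin{equation}\label{width}
\max_{P_i}u_l^++\max_{P_i}u_l^--(u_l^++u_l^-)(p)=b_{il}+c_l\cdot\pi(p)\qquad\text{for }p\in P_i.
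\end{equation}
The left side is non-negative. In particular $b_{il}\geq0$ for $i\in G$, and $\sum_{i\notin G}b_{il}+c_l\cdot\bar z\geq0$. Summing \eqref{width} over points $p_i\in P_i$ with sum $x$ gives the width of $F$ in direction $t_l$. Therefore
\[w\geq\sum_ib_{il}+c_l\cdot y\geq c_l\cdot(y-\bar z)\geq\eta\sum_jc_{lj}.\]
Thus $\gamma_l=\sum_jc_{lj}$ is bounded. We also have $\sum_ib_{il}\leq w$, and $b_{il}\geq-A\gamma_l$ for each of the at most $A$ indices $i\notin G$. Hence the numbers $b_{il}^+=\max(b_{il},0)$ have a bounded sum over $i$.

The coordinates $(\pi,-u_1^+,\ldots,-u_\ell^+)$ on $M_\R$ preserve volume. In these coordinates, \eqref{width} shows that $P_i$ lies in a translate of $a_i\Theta+\sum_lb_{il}^+S_l$, where $S_l$ is the unit segment in the $l$-th of the last $\ell$ coordinates and
\[\Theta=\{(z,s):z\in\Delta_m,\ 0\leq s_l\leq c_l\cdot z\ \text{ for all }l\}.\]
The integral over $\Delta_m$ of a monomial of degree $e$ in $z_0,\ldots,z_m$ is at most $e!/(m+e)!$. So for $J\subseteq\{1,\ldots,\ell\}$, the mixed volume of the segments $S_l$, $l\in J$, and $n-|J|$ copies of $\Theta$ is
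\[(n-|J|)!\int_{\Delta_m}\prod_{l\notin J}(c_l\cdot z)\,dz\leq\ell!\prod_{l\notin J}\gamma_l.\]
Mixed volumes with a repeated segment vanish. By monotonicity and multilinearity,
\[\MV(P_1,\ldots,P_k,P_{i_1},\ldots,P_{i_d})\leq A^{A+d}\,\ell!\,\prod_{l=1}^\ell\Big(\gamma_l+(d+1)\sum_{i=1}^kb_{il}^+\Big),\]
and the right side is bounded.
\end{proof}

\end{document}
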